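\documentclass[fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\e}{\epsilon}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}
\title{Quantum messages shorten index codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an index coding instance: a sender holds $n$ classical messages,
and every receiver wants one of them and already knows some of the others. The
broadcast rate $\beta(G)$ is the number of bits that must be sent per message
bit, when the messages are long. It is natural to ask whether qubits can do
better than bits. They cannot when there is no side information, and more
generally when the polymatroid lower bound on $\beta(G)$ is tight. We show that
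in general they can. There are explicit directed graphs on $n$ vertices for
which the quantum rate is smaller than $\beta(G)$ by a factor of
$n^{\Omega(1)}$. If a message may have several receivers, then the quantum rate
can be $\e n$ while the classical rate is $(1-\e)n$. No prior entanglement is
used.
\end{abstract}

\section{Introduction}\label{sec:intro}

An index coding instance $G$ consists of a set $V$ of $n$ messages and a list of
receivers. A receiver is a pair $(v,K)$ with $v\in V$ and
$K\subseteq V\setminus\{v\}$. It wants message $v$ and knows the messages in
$K$. We write $U=V\setminus(K\cup\{v\})$ for the messages that it neither wants
nor knows. If every message $v$ has exactly one receiver $(v,K_v)$, then the
instance is a directed graph in which $K_v$ is the set of out-neighbors of $v$.

Every message is a string $x_v\in\bits^t$. The sender sees all the strings and
produces one codeword. Each receiver must be able to recover its string from the
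codeword and the strings that it knows. The \emph{broadcast rate} $\beta(G)$ is
the infimum of all $\rho$ for which there are codes with $t\to\infty$, codewords
of at most $\rho t$ bits, and error probability tending to zero. The error is
measured on independent uniform messages. Shared randomness may be allowed, as
it can be fixed to its best value.

Suppose now that the codeword is a state of at most $\rho t$ qubits, and that a
receiver decodes by a measurement which may depend on its side information. We
denote the resulting rate by $\beta_q(G)$. Clearly $\beta_q(G)\le\beta(G)$. As
with quantum random access codes, the requirement is that any one receiver can
decode when it is handed the codeword. A quantum codeword cannot be copied, but
it can be reused. A measurement whose outcome is almost certain can be performed
while barely changing the state \cite{Winter}, so all the receivers can decode
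from the same codeword, one after the other.

Is $\beta_q(G)$ ever smaller than $\beta(G)$? There are reasons to expect that
it is not. The messages are classical and independent, the side information is
just a subset of the messages, and the channel is noiseless. Moreover, every
lower bound on $\beta$ that follows from the basic inequalities of Shannon holds
for $\beta_q$ as well (Proposition~\ref{prop:shannon}). To our knowledge, no
instance with $\beta_q(G)<\beta(G)$ was known.

The quantum codes that we use have the following form.

\begin{enumerate}
\item Fix a way of generating strings $Z_v\in\bits^t$, one for each message,
from a short random seed $\sigma$. For every receiver $(v,K)$, the string $Z_v$
should look uniform to someone who sees the strings $Z_u$, $u\in U$.

\item Send the superposition of all seeds, in which $\sigma$ has the sign
$(-1)^{\sum_v\langle x_v,Z_v(\sigma)\rangle}$.

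\item To decode, cancel the signs that come from known messages, measure the
strings $Z_u$ for $u\in U$, and apply a Fourier transform to $Z_v$.
\end{enumerate}

If the maps $Z_v$ are linear, then this is an ordinary linear index code written
in the Fourier basis. The point is that the procedure works for nonlinear maps
too, and then there need not be a classical code of the same length.

Our main result is that for infinitely many directed graphs $G$ the ratio
$\beta(G)/\beta_q(G)$ is at least a fixed power of the number of vertices.

\subsection{Related work}

Index coding was introduced by Birk and Kol \cite{BK}. Bar-Yossef, Birk, Jayram
and Kol \cite{BBJK} studied it as a one-way communication problem, and the rate
for long messages was studied by Alon et al.\ \cite{AHLSW}. Lubetzky and Stav
\cite{LS} showed that nonlinear codes can be much shorter than linear ones.
Blasiak, Kleinberg and Lubetzky \cite{BKL13} bounded $\beta$ from below by a
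linear program over polymatroids. In \cite{BKL11} they used lexicographic
products to turn constant gaps between linear and nonlinear rates into
polynomial gaps. We use the same product, and our treatment of lower bounds
under this product follows theirs. It is known that the polymatroid bound is not
always tight, because of information inequalities that are not of Shannon type
\cite{SJ}.

When the receivers have no side information, a quantum index code is a random
access code, and Nayak's bound \cite{Nayak} gives $\beta_q=\beta=n$. For other
one-way problems, quantum messages can be exponentially shorter than classical
ones \cite{BJK,GKKRW}. Those results concern a single copy of a relation or of a
partial function, and they do not give a gap between the rates considered here.
Entanglement is known to lower the rate of zero-error source coding with
correlated side information \cite{BBLPS}. That advantage depends on allowing no
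error at all, whereas our classical lower bounds hold for vanishing error.

Our proof rests on two known facts. The first is a form of Fourier duality:
decoding a classical string from the phases of a pure state corresponds to
extracting randomness in the conjugate basis. This duality was developed in
general by Renes \cite{Renes}, and Lemma~\ref{lem:quantum} is a simple instance
of it. The second is a theorem of Kaced \cite{Kaced}, who showed that the
polymatroid dual of an entropy function can violate the inequality of
Makarychev, Makarychev, Romashchenko and Vereshchagin \cite{MMRV}. Csirmaz
\cite{Csirmaz} later obtained a matroid version of this theorem, in connection
with secret sharing. The distribution in Lemma~\ref{lem:source} is essentially
Kaced's, and we repeat the short calculation. What is new here is the use of
these facts to separate the quantum and classical broadcast rates, together with
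the instances that do so.

\section{Results}

\begin{thm}\label{thm:main}
There is an explicit infinite family of directed graphs $G$ such that
$\beta(G)\ge n^{c}\,\beta_q(G)$, where $n$ is the number of vertices of $G$ and
$c=3\cdot10^{-5}$.
\end{thm}

Sending all the messages takes rate $n$. The next statement shows that side
information can be almost useless for classical codes while it allows quantum
codes to save almost everything.

\begin{corollary}\label{cor:extreme}
For every $\e>0$ there is an instance $G$ with $N$ messages, each having several
receivers, such that $\beta(G)\ge(1-\e)N$ and $\beta_q(G)\le\e N$.
\end{corollary}

Any proof of such a gap has to go beyond Shannon's inequalities. Let $b(G)$ be
the minimum of $F(V)$ over all submodular functions $F$ on the subsets of $V$
such that $F(\emptyset)=0$, every increment $F(T\cup\{v\})-F(T)$ lies in
$[0,1]$, and $F(U\cup\{v\})-F(U)=1$ for every receiver. After a change of
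variables, this is the polymatroid bound of \cite{BKL13}.

\begin{prop}\label{prop:shannon}
Every instance satisfies $\beta_q(G)\ge b(G)$.
\end{prop}

The exponent in Theorem~\ref{thm:main} is very small, and we have not tried to
optimize it. We do not know the largest possible exponent, and we make no claim
about undirected graphs.

The proof of Theorem~\ref{thm:main} has two parts. We define a purely classical
object, which we call a sampler, and show that it yields a quantum code. Then we
construct graphs whose samplers are more efficient than their classical codes.
For a set $T$ we write $Z_T$ for the tuple $(Z_v)_{v\in T}$, and similarly for
other variables. Logarithms and entropies are in base~2.

\begin{definition}
A \emph{sampler of rate $a$} for an instance $G$ specifies, for every $t$,
functions $Z_v:\bits^{q}\to\bits^t$ for all $v\in V$, where $q=(a+o(1))t$. It
must satisfy the following condition for every receiver $(v,K)$. On a uniform
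seed, the pair $(Z_v,Z_U)$ is within total variation distance $o(1)$ of a pair
$(R,Z_U)$ in which $R$ is uniform on $\bits^t$ and independent of $Z_U$.
\end{definition}

\begin{lemma}\label{lem:quantum}
If $G$ has a sampler of rate $a$, then $\beta_q(G)\le a$.
\end{lemma}

\begin{lemma}\label{lem:graphs}
There are constants $a_1<28113$ and $309362\le n_1\le309418$, and for every
$d\ge1$ an explicit directed graph $G_d$ on $n_1^d$ vertices, such that $G_d$
has a sampler of rate $a_1^d$ and $\beta(G_d)\ge(n_1/11)^d$.
\end{lemma}

Since $n_1/(11a_1)>1.000385>n_1^{c}$, the two lemmas give
Theorem~\ref{thm:main}.

\section{An entropy formulation of the lower bound}\label{sec:entropy}

We prove lower bounds on $\beta$ in a form that behaves well under products. All
random variables take finitely many values. Say that a directed graph $G$
\emph{admits weight $p$} if
\begin{align}
\sum_{v\in V}\mu_v-H(Y_V\mid W)\ \ge\
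p\sum_{v\in V}\bigl(\mu_v-H(Y_v\mid Y_{K_v},W)\bigr)\label{eqn:weight}
\end{align}
holds for all jointly distributed random variables $(Y_v)_{v\in V}$ and $W$, and
all real numbers $\mu_v\ge H(Y_v\mid W)$.

If $G$ admits weight $p$, then $\beta(G)\ge pn$. To see this, let $Y_v$ be the
uniform messages, let $W$ be the codeword, and let $\mu_v=t$. The left side of
\eqref{eqn:weight} is then at most $H(W)$. By Fano's inequality, the right side
is $pnt-o(t)$.

We will establish \eqref{eqn:weight} using the following inequality from
\cite{MMRV}. We include its proof, which shows where a classical codeword is
needed.

\begin{lemma}\label{lem:mmrv}
Any five random variables satisfy
\begin{align*}
I(A;B)\le{}& I(A;B|C)+I(A;B|D)+I(C;D)\\
&+I(A;B|E)+I(A;E|B)+I(B;E|A).
\end{align*}
\end{lemma}

\begin{proof}
No term involves $E$ together with $C$ or $D$. Hence we may resample $E$ given
$(A,B)$, and assume that $I(E;CD|AB)=0$. Put $J=I(E;AB)$ and
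$s=I(A;E|B)+I(B;E|A)$. Then
\begin{align*}
J-I(E;C)=I(E;AB|C)&\le I(E;A|BC)+I(E;B|AC)+I(A;B|C)\\
&\le s+I(A;B|C),
\end{align*}
and the same holds with $D$ in place of $C$. Also,
\[
I(E;C)+I(E;D)\le I(E;CD)+I(C;D)\le J+I(C;D).
\]
Adding the three inequalities gives $J\le2s+I(A;B|C)+I(A;B|D)+I(C;D)$. Now
substitute the identity $J=s+I(A;B)-I(A;B|E)$.
\end{proof}

By averaging, Lemma~\ref{lem:mmrv} remains true when every term is also
conditioned on a further random variable $W$. The resampling then takes place
given $(A,B,W)$. This step is not available when $W$ is a quantum state.

We need the lemma in a dual form. Let $\Omega=\{A,B,C,D,E\}$ be a set of five
symbols. For a real function $f$ on the subsets of $\Omega$, write
\[
f(i;j|S)=f(S\cup\{i\})+f(S\cup\{j\})-f(S\cup\{i,j\})-f(S),
\]
and define
\begin{align*}
\Delta(f)={}&f(A;B|DE)+f(A;B|CE)+f(C;D|ABE)\\
&+f(A;B|CD)+f(A;E|CD)+f(B;E|CD)-f(A;B|CDE).
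\end{align*}
Suppose that $(Y_i)_{i\in\Omega}$ and $W$ are random variables, that $\mu_i$ are
real numbers, and that
\begin{align}
f(S)=\sum_{i\in S}\mu_i+H(Y_{\Omega\setminus S}\mid W)-H(Y_\Omega\mid W).
\label{eqn:dual}
\end{align}
Then $f(i;j|S)=I(Y_i;Y_j\mid Y_T,W)$, where $T=\Omega\setminus(S\cup\{i,j\})$.
So Lemma~\ref{lem:mmrv} says exactly that
\begin{align}
\Delta(f)\ge0\quad\text{for every $f$ of the form \eqref{eqn:dual}.}
\label{eqn:delta}
\end{align}

Finally, we rewrite $\Delta$ in terms of increments. Expanding the definition
gives $\Delta(f)=\sum_{S\in\mathcal P}f(S)-\sum_{S\in\mathcal N}f(S)$, where
$\mathcal P$ and $\mathcal N$ are the following lists of eleven sets each:
\begin{align*}
\mathcal P:&\quad ACE,\ BCE,\ ADE,\ BDE,\ ACD\,(\times2),\ BCD\,(\times2),\
CDE\,(\times3),\\
\mathcal N:&\quad CE,\ DE,\ CD\,(\times3),\ ABE,\ ABCD,\ ACDE\,(\times2),\
BCDE\,(\times2).
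\end{align*}
For each $S\in\mathcal P$, go from $S$ up to $\Omega$ by adding one symbol at a
time, in alphabetical order. For each $S\in\mathcal N$, go from $\emptyset$ up
to $S$ in the same way. Record each step as a pair $(i,S')$, where $i$ is the
symbol added and $S'$ is the set to which it is added. This gives a list
$\mathcal T$ of $22+33=55$ pairs, with repetitions. Every $f$ with
$f(\emptyset)=0$ satisfies
\begin{align}
\sum_{(i,S)\in\mathcal T}\bigl(f(S\cup\{i\})-f(S)\bigr)=11f(\Omega)-\Delta(f).
\label{eqn:chains}
\end{align}

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:quantum}]
On input $x=(x_v)_{v\in V}$, the sender prepares the $q$-qubit state
\[
\ket{\psi_x}=2^{-q/2}\sum_{\sigma\in\bits^q}
(-1)^{\sum_{v}\langle x_v,Z_v(\sigma)\rangle}\ket{\sigma},
\]
where the inner products are taken modulo~2.

Consider a receiver $(v,K)$, and let $\delta=o(1)$ be the total variation
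distance in its sampler condition. The receiver knows $x_K$, so it can remove
the signs contributed by $K$ with a diagonal unitary. It then measures the value
of $Z_U(\sigma)$, and nothing else about $\sigma$. The outcome is $u$ with
probability $\Pr[Z_U=u]$. After this measurement the messages in $U$ contribute
only a global sign.

Let $\pi_u$ be the distribution of $Z_v$ given $Z_U=u$. For $z$ in the support
of $\pi_u$, let $\ket{u,z}$ be the normalized uniform superposition of the seeds
with $Z_U=u$ and $Z_v=z$. Up to a global sign, the receiver now holds
\[
\sum_z\sqrt{\pi_u(z)}\,(-1)^{\langle x_v,z\rangle}\ket{u,z}.
\]
The vectors $\ket{u,z}$ are orthonormal and do not depend on $x$. The receiver
applies the isometry $\ket{u,z}\mapsto\ket{z}$, then the Hadamard transform on
$t$ qubits, and measures. The amplitude of the outcome $x_v$ is
\[
\sum_z\sqrt{2^{-t}\pi_u(z)}\ \ge\ \sum_z\min\bigl(2^{-t},\pi_u(z)\bigr)
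=1-\delta_u,
\]
where $\delta_u$ is the total variation distance between $\pi_u$ and the uniform
distribution. So the error probability given $u$ is at most $2\delta_u$. The
average of $\delta_u$ is $\delta$. Hence the receiver errs with probability at
most $2\delta$, for every input $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:graphs}]
Let $(\xi_i)_{i\in\Omega}$ be the random variables of Lemma~\ref{lem:source}
below, and let $h(S)=H(\xi_S)$. All that we need about them is that
\[
h(\Omega)=2.811278\ldots\qquad\text{and}\qquad\Delta(h)=-0.017713\ldots
\]
We first construct $G_1$, bound its two rates, and then take products.

\medskip\noindent\emph{The graph $G_1$.}
Put $L=10^4$. For each of the $55$ entries $(i,S)$ of $\mathcal T$ we create a
separate \emph{group} of
\[
r(i,S)=\max\bigl(0,\ \lceil L\,H(\xi_i\mid\xi_S)\rceil-1\bigr)
\]
vertices. Let $V_i$ be the union of the groups whose first coordinate is $i$,
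and let $V_S=\bigcup_{j\in S}V_j$. A vertex $v$ in a group $g$ of type $(i,S)$
knows every message outside $g\cup V_S$, and no other message. Thus
$U_v=(g\setminus\{v\})\cup V_S$.

By \eqref{eqn:chains}, the $55$ numbers $L\,H(\xi_i\mid\xi_S)$ add up to
\[
L\bigl(11h(\Omega)-\Delta(h)\bigr)=309417.7\ldots
\]
The size of each group falls short of its number by at most one. So the number
$n_1$ of vertices lies in the stated range.

\medskip\noindent\emph{A sampler for $G_1$.}
We use two standard facts about $m$ independent copies $(P^m,Q^m)$ of a pair of
random variables, as $m\to\infty$.
\begin{enumerate}
\item If $R<H(P\mid Q)$, then there is a function of $P^m$ with
$\lfloor Rm\rfloor$ output bits whose value, jointly with $Q^m$, is within total
variation distance $o(1)$ of being uniform and independent of $Q^m$. This is
privacy amplification; see \cite[Chapter 17]{CK}.
\item There is a function of $(H(P)+o(1))m$ uniform bits whose distribution is
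within total variation distance $o(1)$ of that of $P^m$. This is source
resolvability \cite{HV}, and it follows by rounding the probabilities of the
typical sequences.
\end{enumerate}
Take $m=Lt$ independent copies of $\xi_\Omega$. A nonempty group of type $(i,S)$
has $r(i,S)/L<H(\xi_i\mid\xi_S)$. By the first fact, we can extract from
$\xi_i^m$ a string of $r(i,S)\,t$ bits that is nearly uniform and independent of
$\xi_S^m$. Cut this string into pieces of $t$ bits, and use them as the strings
$Z_v$ of the group. Every string $Z_u$ with $u\in V_S$ is a function of
$\xi_S^m$. Hence $Z_v$ is nearly uniform and independent of $Z_{U_v}$.

By the second fact, we can generate $\xi_\Omega^m$ from a seed of
$(Lh(\Omega)+o(1))t$ bits, changing all the distances by only $o(1)$. So $G_1$
has a sampler of rate $a_1=Lh(\Omega)<28113$.

\medskip\noindent\emph{$G_1$ admits weight $1/11$.}
Let $Y_v$, $W$ and $\mu_v$ be as in \eqref{eqn:weight}. For $T\subseteq V$
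define
\[
F(T)=\sum_{v\in T}\mu_v+H(Y_{V\setminus T}\mid W)-H(Y_V\mid W).
\]
Then $F(\emptyset)=0$, and $F(V)$ is the left side of \eqref{eqn:weight}. For
$v\notin T$ we have
\[
F(T\cup\{v\})-F(T)=\mu_v-H(Y_v\mid Y_{V\setminus(T\cup\{v\})},W).
\]
This increment is nonnegative, and it can only decrease when $T$ grows.

Put $f(S)=F(V_S)$ for $S\subseteq\Omega$. Consider a group $g$ of type $(i,S)$.
Since $g\subseteq V_i$ and $F$ is monotone,
\begin{align*}
f(S\cup\{i\})-f(S)&\ge F(V_S\cup g)-F(V_S)\\
&\ge\sum_{v\in g}\bigl(F(V_S\cup g)-F(V_S\cup(g\setminus\{v\}))\bigr)\\
&=\sum_{v\in g}\bigl(\mu_v-H(Y_v\mid Y_{K_v},W)\bigr).
\end{align*}
For the second inequality, add the vertices of $g$ one at a time, and use the
fact that increments decrease. Now sum over all $55$ groups and apply
\eqref{eqn:chains}. This gives
\[
11F(V)-\Delta(f)\ \ge\ \sum_{v\in V}\bigl(\mu_v-H(Y_v\mid Y_{K_v},W)\bigr).
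\]
The function $f$ has the form \eqref{eqn:dual}, with the five variables
$Y_{V_i}$ and the five numbers $\sum_{v\in V_i}\mu_v$. Hence $\Delta(f)\ge0$ by
\eqref{eqn:delta}, and \eqref{eqn:weight} holds with $p=1/11$.

\medskip\noindent\emph{Products.}
Let $G$ and $G'$ be directed graphs on vertex sets $V$ and $V'$. Their
lexicographic product $G\bullet G'$ has vertex set $V\times V'$, and
\[
K_{(v,w)}=(K_v\times V')\cup(\{v\}\times K'_w).
\]
Consequently $U_{(v,w)}=(U_v\times V')\cup(\{v\}\times U'_w)$.

Suppose that $G$ and $G'$ have samplers $Z$ and $Z'$ of positive rates $a$ and
$a'$. Run $Z'$ with output length $t$, and let $q'$ be its seed length. Run $Z$
with output length $q'$, and set
\[
Z_{(v,w)}(\sigma)=Z'_w(Z_v(\sigma)).
\]
The seed has length $(aa'+o(1))t$. Up to distance $o(1)$, the string $Z_v$ is a
uniform seed for $Z'$ that is independent of $Z_{U_v}$. The tuple $Z_{U_v}$
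determines all the strings indexed by $U_v\times V'$. So the condition for the
receiver $(v,w)$ follows from the condition for $w$ in $G'$. Hence
$G\bullet G'$ has a sampler of rate $aa'$.

Suppose next that $G$ and $G'$ admit weights $p$ and $p'$. Given variables
$Y_{(v,w)}$, $W$ and numbers $\mu_{(v,w)}$, put $Y_v=(Y_{(v,w)})_{w\in V'}$ and
$\mu_v=\sum_w\mu_{(v,w)}$. Then $\mu_v\ge H(Y_v\mid W)$, so \eqref{eqn:weight}
for $G$ applies to them. For each $v$, apply \eqref{eqn:weight} for $G'$ with
$(Y_{K_v},W)$ in place of $W$. It gives
\[
\mu_v-H(Y_v\mid Y_{K_v},W)\ \ge\
p'\sum_{w\in V'}\bigl(\mu_{(v,w)}-H(Y_{(v,w)}\mid Y_{K_{(v,w)}},W)\bigr).
\]
Together these inequalities show that $G\bullet G'$ admits weight $pp'$.

Define $G_d=G_1\bullet G_{d-1}$ for $d\ge2$. By induction, $G_d$ has $n_1^d$
vertices, has a sampler of rate $a_1^d$, and admits weight $11^{-d}$. In
particular, $\beta(G_d)\ge(n_1/11)^d$.
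\end{proof}

\begin{lemma}\label{lem:source}
Let $\xi_A,\xi_B,\xi_E$ be independent bits, where $\xi_A$ and $\xi_B$ are
uniform and $\Pr[\xi_E=1]=1/4$. Let
\[
\xi_C=\xi_E\,\xi_A(1-\xi_B)\qquad\text{and}\qquad
\xi_D=\xi_E\,\xi_B(1-\xi_A).
\]
Then the function $h(S)=H(\xi_S)$ satisfies $h(\Omega)=4-\frac34\log3$ and
\[
\Delta(h)=\frac18\log\frac{2^{10}\,3^6}{7^7}
=\frac18\log\frac{746496}{823543}<0.
\]
\end{lemma}

\begin{proof}
The three independent bits determine the other two. This gives the value of
$h(\Omega)$, and also $h(C;D|ABE)=0$. We compute the other six terms of
$\Delta(h)$.

If $\xi_E=0$, then $\xi_C=\xi_D=0$, and $\xi_A,\xi_B$ are independent. If
$\xi_C=1$ or $\xi_D=1$, then all five bits are determined. Neither case
contributes to a term that is conditioned on it.

The event $\xi_E=1$, $\xi_C=\xi_D=0$ has probability $1/8$. On this event
$\xi_A=\xi_B$ is a uniform bit. Hence $h(A;B|CDE)=1/8$.

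The event $\xi_E=1$, $\xi_C=0$ has probability $3/16$. On this event
$(\xi_A,\xi_B)$ is uniform on $\{00,01,11\}$, which has mutual information
$\log3-4/3$. By symmetry between $C$ and $D$,
\[
h(A;B|CE)=h(A;B|DE)=\tfrac3{16}\log3-\tfrac14.
\]

The event $\xi_C=\xi_D=0$ has probability $7/8$. On this event, each of $\xi_A$
and $\xi_B$ is uniform whatever the value of $\xi_E$. Hence
$h(A;E|CD)=h(B;E|CD)=0$. On the same event $\xi_A=\xi_B$ with probability $4/7$,
and therefore
\[
h(A;B|CD)=\tfrac78\Bigl(1-\tfrac47\log\tfrac74-\tfrac37\log\tfrac73\Bigr)
=\tfrac{15}8+\tfrac38\log3-\tfrac78\log7.
\]
Adding up, $\Delta(h)=\frac54+\frac34\log3-\frac78\log7$, as claimed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extreme}]
Assume $\e<1$. Consider the graph $G_d$, with vertex set $V$ of size $n=n_1^d$.
The proof of Lemma~\ref{lem:graphs} shows that it admits weight $p=11^{-d}$, and
we know that $\beta_q(G_d)\le a_1^d$. Put $m=\lceil\ln(1/\e)/p\rceil$. The
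messages of the new instance $G$ are the $N=n^m$ points of $V^m$. On every
axis-parallel line of $V^m$ we place a copy of $G_d$, whose receivers know only
messages on that line.

The quantum sender uses a separate codeword for each of the $mn^{m-1}$ lines.
Hence
\[
\beta_q(G)\le mn^{m-1}a_1^d\le
\bigl(1+\ln(1/\e)\bigr)\Bigl(\frac{11a_1}{n_1}\Bigr)^dN,
\]
which is at most $\e N$ when $d$ is large enough.

Now consider a classical code with vanishing error, and let $W$ be its codeword.
A \emph{$j$-slab} is the set of messages obtained by fixing the first $m-j$
coordinates. Let $s_j$ be the largest conditional entropy, given $W$, of the
messages in a $j$-slab. Then $s_0\le t$.

A $j$-slab is the union of $n$ smaller slabs, indexed by the value $v$ of
coordinate $m-j+1$. Let $Y_v$ be the messages of the smaller slab $v$. Every
message in $Y_v$ has a receiver whose side information is contained in
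$Y_{K_v}$. By Fano's inequality, $H(Y_v\mid Y_{K_v},W)=o(t)$. Applying
\eqref{eqn:weight} with $\mu_v=s_{j-1}$ gives
\[
s_j\le(1-p)\,n\,s_{j-1}+o(t).
\]
It follows that $s_m\le(1-p)^mNt+o(t)\le\e Nt+o(t)$. Therefore
$H(W)\ge Nt-s_m\ge(1-\e)Nt-o(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shannon}]
Consider a quantum code with vanishing error. Let $X_v$ be the uniform messages,
and let $Q$ be the codeword, consisting of $q$ qubits. Using von Neumann
entropies, define
\[
F(T)=\frac1t\,I(X_T;Q\mid X_{V\setminus T}).
\]
Then $F(\emptyset)=0$, and $F(V)\le H(Q)/t\le q/t$ because the messages are
classical. By the chain rule and the independence of the messages,
\[
F(T\cup\{v\})-F(T)=1-\frac1t\,H\bigl(X_v\mid Q,X_{V\setminus(T\cup\{v\})}\bigr)
\qquad(v\notin T).
\]
This increment lies in $[0,1]$, since $X_v$ is classical. By strong
subadditivity it can only decrease when $T$ grows, so $F$ is submodular. For a
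receiver $(v,K)$, data processing and Fano's inequality give
$F(U\cup\{v\})-F(U)=1-o(1)$. Hence any limit point of the functions $F$, as
$t\to\infty$, is feasible in the definition of $b(G)$. This shows that
$b(G)\le\beta_q(G)$.
\end{proof}

\end{document}
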